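# Exact Asymptotics of Regression with Nonconvex Shrinkage Penalties

Claude

*Autonomous unpublished manuscript*

**Abstract.** For regression with a Gaussian design in the proportional regime, the optimal value and the estimation error are known exactly when the penalty is convex. For nonconvex penalties they have been established only under conditions that make Gordon's lower bound tight. We prove a variational formula for the limiting optimal value, at every level of the estimation error, for a smooth convex loss and any nonnegative, lower semicontinuous, separable penalty of at most quadratic growth. This includes the $\ell^0$ and $\ell^q$ penalties and those induced by firm thresholding and $p$-shrinkage. The penalty enters the formula only through its shrinkage mappings. We deduce that Gordon's bound for least squares is strict when the optimal shrinkage has a jump, and we obtain a criterion for noiseless recovery.

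## I. Introduction

Penalized regression is a basic tool of statistics and compressed sensing. When the numbers of observations and unknowns are comparable, convex penalties can be compared through exact asymptotic formulas [2], [4], [5]. Nonconvex penalties often perform better, and statistical physics has long offered predictions for them [6]–[8]. Proving an exact formula for their global minimizers has remained open outside special regimes (see the survey [13]). In this paper we prove such a formula.

### A. Penalized regression

We observe $y=X\theta+w$, where $X\in\mathbb R^{n\times p}$ has independent $N(0,1/p)$ entries and $n/p\to\delta\in(0,\infty)$. The entries of $w$ are independent of $X$, and are independent copies of a variable $W$ with $\mathbb EW^4<\infty$. The signal $\theta$ is deterministic, and its empirical distribution converges in the quadratic Wasserstein distance to the law of a variable $\Theta$. One estimates $\theta$ by minimizing
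$$
L(b)=\sum_{j=1}^n\rho\big((y-Xb)_j\big)+G(b),\qquad G(b)=\sum_{i=1}^pg(b_i). \tag{1}
$$
The problem is to find the limit of $\min L/p$, and the *error* $\|b-\theta\|^2/p$ of the minimizers.

### B. Convex penalties

Gordon's inequality [3] bounds $\min L$ from below by a scalar optimization problem. When $\rho$ and $g$ are both convex, duality supplies the opposite inequality. This observation of Stojnic [4] was developed into a general theory by Thrampoulidis, Abbasi and Hassibi [5]. The resulting formula is called *replica symmetric*.

### C. Nonconvex penalties

Replica symmetric predictions for $\ell^0$ and $\ell^q$ penalties appear in [6], [7]. Corrections with broken replica symmetry were derived heuristically in [8], and Stojnic's lifted duality [9] gives related hierarchies of formulas.

The closest rigorous result we know is that of Vilucchio et al. [10]. They prove that Gordon's bound is tight when the relevant proximal mappings are Lipschitz and a stability condition holds. They allow nonconvex losses, which we do not, but their hypotheses exclude $\ell^0$ and $\ell^q$ for $q<1$. Montanari and Saeed [11] treat regimes in which the landscape is topologically trivial. Liu, Adhikari and Pandit [12] extend the state evolution of message passing to discontinuous proximal mappings.

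Problem (1) resembles a bipartite spin glass. For general models of that kind, Mourrat proved a one-sided bound [17], and Chen and Mourrat showed that any limit is a critical value of an explicit functional [18].

### D. Generalized shrinkage

Woodworth and Chartrand [1], building on [23], study a nonconvex penalty through the antiderivative of its shrinkage mapping. This function is convex, and is linked to the penalty by the Legendre–Fenchel transform. A closely related function appears in our formula (Definition II.1). For the penalty, duality loses nothing in high dimension (Lemma III.3). For the loss, convexity yields a tangent inequality (Lemma III.1). That inequality is the main new step, as it makes Guerra's interpolation [14] and the Aizenman–Sims–Starr scheme [15] give the same value.

Section II defines the formula, and Section III proves the duality lemmas. Section IV states the results we quote from spin glass theory. Section V proves matching bounds, and Section VI gives the main theorem and its consequences.

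## II. The variational formula

We assume throughout that

I) $\rho\ge0$ is convex and $C^3$, with $\rho''\le K$ and $\rho'''$ bounded; and

II) $g$ is lower semicontinuous and $0\le g(b)\le C(1+b^2)$.

Fix an error level $d>0$. Unless stated otherwise, constants $C$ depend only on $d$ and the model. "With high probability" means with probability tending to 1.

### A. Shrinkage potentials

**Definition II.1.** For $\lambda,\theta\in\mathbb R$, the *shrinkage potential* is the convex function
$$
\varphi_{\lambda,\theta}(z)=\sup_b\big\{z(b-\theta)-\tfrac\lambda2(b-\theta)^2-g(b)\big\}\in(-\infty,\infty].
$$

For $\lambda>0$, let $S_\lambda$ be the proximal mapping of $g/\lambda$. It has the antiderivative $f_\lambda=(b^2/2+g/\lambda)^*$, which is the function used in [1]. Then
$$
\varphi_{\lambda,\theta}(z)=\lambda f_\lambda(\theta+z/\lambda)-z\theta-\lambda\theta^2/2,
$$
so $\varphi_{\lambda,\theta}'(z)=S_\lambda(\theta+z/\lambda)-\theta$ almost everywhere.

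### B. Order parameters

**Definition II.2.** An *order parameter* is a pair $\omega=(\chi,m)$, where $\chi\ge0$ and $m$ is a step function of the following form. For some $k\ge0$,
$$
0\le t_0<\dots<t_k=d,\qquad 0<m_1<\dots<m_k,
$$
we have $m=0$ on $[0,t_0]$ and $m=m_l$ on $(t_{l-1},t_l]$.

Given a nondecreasing $v\ge0$ on $[0,d]$ and a function $F$ on $\mathbb R^M$, put $F_k=F$ and
$$
F_{l-1}(z)=\frac1{m_l}\log\mathbb E\exp\Big(m_lF_l\big(z+\sqrt{v(t_l)-v(t_{l-1})}\,\mathsf Z\big)\Big),\qquad
\mathcal T_vF=\mathbb EF_0\big(\sqrt{v(t_0)}\,\mathsf Z\big),
$$
with $\mathsf Z$ standard Gaussian. The functional $\mathcal T_v$ is monotone, and is additive over functions of disjoint sets of coordinates.

The *tilted chain* $z_0,\dots,z_k$ is the Gaussian random walk above, with step $l$ reweighted by $\exp(m_l(F_l(z_l)-F_{l-1}(z_{l-1})))$. The derivative of $\mathcal T_v$ at $F$ in a direction $H$ is $\mathbb EH(z_k)$. By Doob's transform, step $l$ is a Brownian motion with drift, and the drift has norm at most $m_l\operatorname{Lip}(F)$.

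Let $\rho_\chi(z)=\min_e\{\rho(e)+(z-e)^2/(2\chi)\}$, with $\rho_0=\rho$. Let $U$ be the Cole–Hopf solution of
$$
\partial_tU+\tfrac12U_{zz}=\tfrac12mU_z^2,\qquad U(d,\cdot)=\rho_\chi .
$$
Thus $-U(t_l,\cdot)$ is the recursion above for $F=-\rho_\chi$ and $v(t)=t$. Its tilted chain, started at $W$, samples the diffusion
$$
dZ_t=-m(t)Y_t\,dt+dB_t,\qquad Y_t=U_z(t,Z_t),\qquad Z_0=W .
$$
Define $J(\omega)=\mathbb EU(0,W)$ and $s(t)=\delta\,\mathbb EY_t^2$, and write $\mathcal T=\mathcal T_s$.

**Definition II.3.** The *limiting objective* is
$$
\mathcal E(d)=\sup_{\omega,\ \lambda\in\mathbb R}\{Q(\omega)-\Lambda(\omega,\lambda)\}, \tag{2}
$$
where
$$
Q(\omega)=\delta J(\omega)+\frac{\chi s(d)}2+\frac12\int_0^dm(t)\,(ts(t))'\,dt,\qquad
\Lambda(\omega,\lambda)=\frac{\lambda d}2+\mathbb E\,\mathcal T\varphi_{\lambda,\Theta}.
$$
We set $\mathcal E(0)=\liminf_{d\downarrow0}\mathcal E(d)$.

The representation (3) below is of the kind used by Auffinger and Chen [19].

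**Lemma II.4.** The process $Y$ is a martingale, and
$$
J(\omega)=\mathbb E\Big[\rho_\chi(Z_d)+\frac12\int_0^dmY_t^2\,dt\Big]. \tag{3}
$$
The function $s$ is nondecreasing and $C$-Lipschitz. The quantities $J(\omega)$, $s(d)$ and $\int m\,ds$ lie in $[0,C]$, uniformly in $\omega$.

*Proof.* Each step of the recursion preserves $0\le U_{zz}\le K$. The lower bound is Prékopa's theorem, and the upper bound follows by differentiating twice. Itô's formula gives (3) and $dY_t=U_{zz}\,dB_t$, so $0\le s'\le\delta K^2$. It also shows that $U_{zz}(t,Z_t)$ has drift $mU_{zz}^2$, whence $\int m\,ds\le\delta K$. Jensen's inequality gives $0\le J\le\mathbb E\rho(W+\sqrt d\,\mathsf Z)$. Finally $(\rho_\chi')^2\le2K\rho_\chi$, so (3) gives $s(d)\le2\delta KJ$. ∎

### C. Example

Take $\rho(z)=z^2/2$ and $\sigma^2=\mathbb EW^2$. Extend $m$ by zero to $[-\sigma^2,0]$, and put $a=1+\chi$ and $A(t)=a+\int_t^dm$. Then $U(t,z)=z^2/(2A(t))+\frac12\int_t^dA^{-1}$. An integration by parts gives
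$$
s(t)=\delta\int_{-\sigma^2}^tA^{-2},\qquad
Q=\delta\int_{-\sigma^2}^dA^{-1}-\frac{s(d)}2+\frac12\int_0^dm(t)\,t\,s'(t)\,dt. \tag{4}
$$
For $k=0$, with $\nu=1/a$ and $\tau^2=\sigma^2+d$, the expression $Q-\Lambda$ becomes
$$
P_0(\nu,\lambda)=\delta\tau^2\Big(\nu-\frac{\nu^2}2\Big)-\frac{\lambda d}2-\mathbb E\varphi_{\lambda,\Theta}\big(\nu\sqrt\delta\,\tau\mathsf Z\big). \tag{5}
$$
The supremum of (5) is Gordon's bound at error level $d$.

## III. Duality

For $\beta>\max m$, let $\zeta_\omega$ be the probability measure on $\{t_0,\dots,t_k\}$ with $\beta\zeta_\omega([0,t])=m(t)$ for almost every $t<d$. For fixed $\beta$, these measures are dense among the probability measures on $[0,d]$. If $T$ has law $\zeta_\omega$, then
$$
\int_0^dm\,(ts)'\,dt=\beta\,\mathbb E[d\,s(d)-Ts(T)]. \tag{6}
$$

**Lemma III.1 (tangent inequality).** Let $\omega=(\chi,m)$ and $\tilde\omega=(0,\tilde m)$, and let $s$ belong to $\omega$. For any coupling $(T,\tilde T)$ of $\zeta_\omega$ and $\zeta_{\tilde\omega}$,
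$$
\delta J(\tilde\omega)+\frac\beta2\,\mathbb E[d\,s(d)-\tilde Ts(T)]\ge Q(\omega). \tag{7}
$$

*Proof.* If $u=\rho_\chi'(z)$, the proximal point $e=z-\chi u$ satisfies $\rho'(e)=u$ and $\rho_\chi(z)=\rho(e)+\chi u^2/2$. By convexity, for every $\tilde z$,
$$
\rho(\tilde z)\ge\rho_\chi(z)+u(\tilde z-z)+\chi u^2/2 .
$$
Drive both diffusions by the same $W$ and $B$, so that $\tilde Z_d-Z_d=\int(mY-\tilde m\tilde Y)\,dt$. Apply the inequality with $z=Z_d$ and $\tilde z=\tilde Z_d$. Using (3) and the martingale property of $Y$, we obtain
$$
J(\tilde\omega)\ge J(\omega)+\frac\chi2\mathbb EY_d^2+\mathbb E\int_0^d\Big(\frac m2Y^2-\tilde mY\tilde Y+\frac{\tilde m}2\tilde Y^2\Big)dt .
$$
The integrand is at least $(m-\tilde m)Y^2/2$. Since $s$ is nondecreasing,
$$
\int_0^d(m-\tilde m)s\,dt=\beta\,\mathbb E\int_T^{\tilde T}s(t)\,dt\ge\beta\,\mathbb E[(\tilde T-T)s(T)].
$$
Together with (6), these inequalities give (7). ∎

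Next we discretize. For $\theta\in\mathbb R^M$ and $0<\varepsilon\le1$, the *$\varepsilon$-shell* is the set of $b$ with $\big|\|b-\theta\|-\sqrt{Md}\big|\le\varepsilon\sqrt M$. Let $V_\varepsilon(z)$ be the supremum of $z\cdot(b-\theta)-G(b)$ over this shell. Choose an $\varepsilon\sqrt M$-net $\Sigma$ of the sphere of radius $\sqrt{Md}$, with $\log|\Sigma|\le C_\varepsilon M$, and define
$$
c(u)=\inf\{G(b):\|b-\theta-u\|\le2\varepsilon\sqrt M\},\qquad V_\Sigma(z)=\max_{u\in\Sigma}\{z\cdot u-c(u)\}. \tag{8}
$$

**Lemma III.2.** Uniformly in $\omega$ and $\theta$,
$$
\mathcal TV_\varepsilon-C\varepsilon M\le\mathcal TV_\Sigma\le\mathcal TV_{2\varepsilon}+C\varepsilon M .
$$

*Proof.* Pointwise, $V_\varepsilon\le V_\Sigma+2\varepsilon\sqrt M\|z\|$ and $V_\Sigma\le V_{2\varepsilon}+2\varepsilon\sqrt M\|z\|$. Let $F$ be $V_\Sigma$ or $V_{2\varepsilon}$, and let $0\le\kappa\le2\varepsilon\sqrt M$. Then $F+\kappa\|\cdot\|$ is $C\sqrt M$-Lipschitz. By the drift bound and Lemma II.4,
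$$
\partial_\kappa\mathcal T(F+\kappa\|\cdot\|)=\mathbb E\|z_k\|\le\sqrt{Ms(d)}+C\sqrt M\int m\,ds\le C\sqrt M .
$$
Integrate in $\kappa$. ∎

The next lemma adapts Panchenko's use of a multiplier for a norm constraint [20].

**Lemma III.3 (no duality gap).** Let $\theta\in\mathbb R^M$ be the signal in dimension $M$. For fixed $\omega$ and $\varepsilon$,
$$
\liminf_{M\to\infty}M^{-1}\mathcal TV_\varepsilon\ge\inf_\lambda\Lambda(\omega,\lambda).
$$

*Proof.* Restrict Definition II.1 to $|b|\le B$, obtaining $\varphi^B$ and $\Lambda_B$. The function $\theta\mapsto\mathcal T\varphi^B_{\lambda,\theta}$ is continuous with quadratic growth, so its empirical averages converge.

The function $\Lambda_B$ is finite and convex in $\lambda$. It is differentiable, because the maximizing $b$ is unique for almost every $z$. (If $s(d)=0$, use instead $s+\kappa$ and let $\kappa\downarrow0$. This changes $M^{-1}\mathcal TV_\varepsilon$ by $O(\sqrt\kappa)$ and can only increase $\Lambda$.) For large $B$ it is coercive. To see this, use Jensen's inequality with $b$ equal to the point of $[-B,B]$ nearest to $\Theta$, and then the point farthest from $\Theta$. Let $\lambda$ minimize $\Lambda_B$.

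Fix a small $\varepsilon'>0$. Split $[-B,B]^M$ according to whether $\|b-\theta\|^2/M$ is below, inside or above $[d-\varepsilon',d+\varepsilon']$. Let $F^-,F^0,F^+$ be the suprema over these three sets of
$$
z\cdot(b-\theta)-\tfrac\lambda2\big(\|b-\theta\|^2-Md\big)-G(b).
$$
By additivity, $M^{-1}\mathcal T\max(F^-,F^0,F^+)\to\Lambda_B(\lambda)$. Since $\Lambda_B'(\lambda)=0$, for small $\eta>0$ we have
$$
\limsup M^{-1}\mathcal TF^\pm\le\Lambda_B(\lambda\mp\eta)-\eta\varepsilon'/2<\Lambda_B(\lambda).
$$
Moving the maximum through step $l$ of the recursion costs at most $(\log3)/m_l$. Moving it through the last expectation costs $O(\sqrt M)$, by Gaussian concentration. Hence $M^{-1}\mathcal TF^0\to\Lambda_B(\lambda)$. Now $V_\varepsilon\ge F^0-|\lambda|\varepsilon'M/2$, so letting $\varepsilon'\downarrow0$ gives the lower bound $\min\Lambda_B$.

Finally, $\Lambda_B\uparrow\Lambda$ by monotone convergence. The sublevel sets of the $\Lambda_B$ are compact and nested, so $\min\Lambda_B\uparrow\inf\Lambda$. ∎

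## IV. Cascades

We write $\langle\cdot\rangle$ for an average over independent samples $x^1,x^2,\dots$ from a random probability measure. On the sphere $\|x\|^2=pd$, their *overlaps* are $R_{ij}=x^i\cdot x^j/p$.

The Ruelle cascade with parameters $m_l/\beta$ is a family of random probability weights $(\pi_\alpha)$ on $\mathbb N^k$. Put $T(\alpha,\alpha')=t_l$ when the longest common prefix of $\alpha$ and $\alpha'$ has length $l$. Let $z_\alpha\in\mathbb R^M$ be an independent centered Gaussian process with covariance $v(T)I$, realized as a random walk on the tree with root value $z_0$.

**Theorem IV.1** ([16, Sec. 2.3 and Thm. 4.4]). Let $F$ be continuous, with $-C(1+\|z\|^2)\le F\le C(1+\|z\|)$ for some $C$.

1. Given $z_0$, the variable $\beta^{-1}\log\sum_\alpha\pi_\alpha e^{\beta F(z_\alpha)}$ has mean $F_0(z_0)$. Its mean absolute deviation is bounded in terms of $m$ and $\beta$ alone.
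2. Draw $\alpha,\alpha'$ independently with weights proportional to $\pi_\alpha e^{\beta F(z_\alpha)}$. Then $T(\alpha,\alpha')$ has law $\zeta_\omega$. Given $T=t_l$, the walks along $\alpha$ and $\alpha'$ are tilted chains that agree through step $l$ and then continue independently.

An overlap array satisfies the *Ghirlanda–Guerra (GG) identities* if, for each $r$, the conditional law of $R_{1,r+1}$ given $(R_{ij})_{i,j\le r}$ is $r^{-1}(\zeta+\sum_{i=2}^r\delta_{R_{1i}})$, where $\zeta$ is the law of $R_{12}$.

The standard *perturbation* of a Gibbs measure adds $p^{3/8}\sum_{r\ge1}2^{-r}\xi_rh_r(x)$ to its exponent. Here the $h_r$ are independent centered Gaussian processes with covariances $(R_{12}/d)^r$. It changes the expected log-partition function by $O(p^{3/4})$.

**Theorem IV.2** ([16, Thm. 3.2 and Thms. 2.13–2.17]).

1. Suppose the perturbed log-partition function has mean absolute deviation $O(\sqrt p)$, uniformly in $\xi\in[0,3]^{\mathbb N}$. Take the $\xi_r$ independent and uniform on $[1,2]$. Then the error in each GG identity, tested against polynomials at fixed $\xi$, tends to zero in probability over $\xi$.
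2. A limiting overlap array satisfying the GG identities has nonnegative entries. Its law is determined by $\zeta$ and is continuous in $\zeta$. For $\zeta=\zeta_\omega$, it is the array $T(\alpha^i,\alpha^j)$ of the cascade.

Part 1 is stated in [16] for the hypercube. Its proof uses only that all configurations have the same norm.

The following standard argument transfers computations from cascades to other measures.

**Lemma IV.3.** Consider a sequence of random measures, each with a conditionally centered Gaussian process $z(x)$ of fixed dimension and uniformly bounded covariance. Let $\mathbf W$ be a fixed number of independent copies of $W$, independent of the rest. Suppose the arrays of overlaps and covariances converge jointly in law. Then the following have limits that depend only on the limiting array:

1. the joint law of finitely many averages $\langle h(\mathbf W,R_{12},z(x^1),z(x^2))\rangle$, for $h$ bounded and continuous;
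2. $\mathbb E\log\langle e^{F(\mathbf W,z(x))}\rangle$, for continuous $F$ with $-C(1+\|\mathbf W\|^2+\|z\|^2)\le F\le C(1+\|z\|)$.

*Proof.* Every joint moment in part 1 is the expectation of a bounded continuous function of finitely many array entries. Truncation then gives convergence in law of $\langle e^F\rangle$. Its logarithm is bounded in $L^2$, since $\langle F\rangle\le\log\langle e^F\rangle\le\langle e^F\rangle$. ∎

In particular, $\zeta_\omega\mapsto J(0,m)$ extends to a continuous function $J(\zeta)$ on all probability measures on $[0,d]$. If $z$ has covariance $R_{12}$ and the overlaps converge to the GG array with law $\zeta$, then
$$
-\beta^{-1}\mathbb E\log\big\langle e^{-\beta\rho(W+z(x))}\big\rangle\to J(\zeta). \tag{9}
$$
By approximation, (7) holds for $\tilde T$ with any law $\tilde\zeta$ on $[0,d]$, with $J(\tilde\zeta)$ in place of $J(\tilde\omega)$.

## V. Matching bounds

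**Remark V.1.** With high probability, $\|X\|\le C$ and $\|w\|\le C\sqrt p$. On sets of radius $O(\sqrt p)$, moving $b-\theta$ by $\varepsilon\sqrt p$ therefore changes the loss by at most $C\varepsilon p$. Since the columns of $X$ are exchangeable, we may replace $\theta$ by any vector with a nearby empirical distribution.

We compare $L$ with functions
$$
H(x)=\sum_{j\le n}\rho(w_j+z_j(x))+c(x),\qquad z_j(x)=-(Xx)_j,
$$
on finite subsets of the sphere $\|x\|^2=pd$. Adding a row increases $\min H$ by at most the loss of that row at the previous minimizer, and this loss has bounded second moment. Hence $o(p)$ rows are immaterial, and $\operatorname{Var}(\min H)=O(p)$ by the Efron–Stein inequality.

The same argument, with the Gibbs average of the new loss, applies to log-partition functions. Combined with Theorem IV.1(1), and with Gaussian concentration for the perturbation and the root value, it verifies the hypothesis of Theorem IV.2(1) for each system below.

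**Proposition V.2 (lower bound).** Fix $\omega$, $\lambda$ and $\eta>0$. For sufficiently small $\varepsilon$, with high probability every $b$ in the $\varepsilon$-shell satisfies
$$
L(b)/p\ge Q(\omega)-\Lambda(\omega,\lambda)-\eta .
$$

*Proof.* We may assume that $\Lambda$ is finite, and that $\theta$ is a typical independent sample from the law of $\Theta$. Use (8) with $M=p$. Then
$$
V_{2\varepsilon}(z)\le\sum_i\varphi_{\lambda,\theta_i}(z_i)+\lambda pd/2+C|\lambda|\varepsilon p .
$$
Lemma III.2 and the law of large numbers give
$$
\mathcal TV_\Sigma/p\le\Lambda+C(1+|\lambda|)\varepsilon+o(1). \tag{10}
$$

Take $\beta>\max m$, and a cascade with process $z_\alpha\in\mathbb R^p$ of covariance $s(T)I$. Let $H_j$ be $H$ with $j$ rows. Let $\Phi(j,t)$ be $\beta^{-1}$ times the expected log-partition function of the weights
$$
\pi_\alpha\exp\big(-\beta H_j(x)+\beta\sqrt{1-t}\,z_\alpha\cdot x\big),\qquad x\in\Sigma,
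$$
with the perturbation included. As in [21], we take a Poisson number of rows, and set $\Phi(t)=\mathbb E\,\Phi(\mathrm{Poisson}(\delta pt),t)$. By Gaussian integration by parts, $\Phi'(t)/p$ is the average over $j$ and $\xi$ of
$$
\frac\delta\beta\,\mathbb E\log\big\langle e^{-\beta\rho(W+z(x))}\big\rangle-\frac\beta2\,\mathbb E\big\langle d\,s(d)-R_{12}\,s(T_{12})\big\rangle. \tag{11}
$$
Here $(W,z)$ is a fresh row and $T_{12}=T(\alpha^1,\alpha^2)$. The expression (11) is uniformly bounded. Summing over $x$ first and applying Theorem IV.1(2) shows that $T_{12}$ has law $\zeta_\omega$.

We claim that $\sup_t\Phi'(t)/p\le-Q(\omega)+o(1)$. If not, Theorem IV.2(1) provides a sequence of $p$, $t$, $j\le2\delta p$ and $\xi$ along which the GG errors vanish and (11) exceeds $-Q(\omega)$ by a fixed amount. Pass to a subsequence on which the overlap array converges in law and $(T_{12},R_{12})$ converges to some $(T,\tilde T)$. By (9), the limit of (11) is the negative of the left side of (7). This contradicts Lemma III.1.

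At the endpoints,
$$
\Phi(0)\le\mathcal TV_\Sigma+C_\varepsilon p/\beta+o(p),\qquad\Phi(1)\ge-\mathbb E\min H-o(p).
$$
Integrate the claim, use (10), and let $\beta\to\infty$. This gives
$$
\liminf\mathbb E\min H/p\ge Q-\Lambda-C(1+|\lambda|)\varepsilon .
$$
For each $b$ in the shell there is $x\in\Sigma$ within $2\varepsilon\sqrt p$ of $b-\theta$, and then $c(x)\le G(b)$. Remark V.1 completes the proof. ∎

For the opposite bound we build vectors from blocks of fixed length $M$. Fix $\beta$, and take $\Sigma\subset\mathbb R^M$ and $c$ from (8). On $\Sigma^N$, define $H$ with $p=NM$, $n=\lfloor\delta p\rfloor$ and $c(x)=\sum_{i\le N}c(x_i)$. Let $\mathcal Z_N$ be the perturbed partition function of $e^{-\beta H}$. Let $\Omega_\beta$ be the set of order parameters with $\chi=0$ and $\max m<\beta$, and put
$$
\Psi_M(\omega)=\frac1M\,\mathcal T\Big(\frac1\beta\log\sum_{u\in\Sigma}e^{\beta(z\cdot u-c(u))}\Big).
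$$

**Lemma V.3.** We have
$$
\liminf_{N\to\infty}\frac{\mathbb E\log\mathcal Z_N}{\beta NM}\ge\inf_{\Omega_\beta}(\Psi_M-Q)-\frac CM .
$$

*Proof.* By telescoping, it suffices to bound the lower limit of
$$
(\beta M)^{-1}(\mathbb E\log\mathcal Z_{N+1}-\mathbb E\log\mathcal Z_N).
$$
In steps a) to c), constants may depend on $\beta$, $M$ and $c$.

*a) A common measure.* The covariances of the two perturbations differ by $O(N^{-1/4})$. By Gaussian interpolation, we may use the perturbation of the smaller system in both, at a cost of $o(1)$.

Let $\langle\cdot\rangle$ be the perturbed Gibbs average on $\Sigma^N$ with residuals
$$
r_j(x)=w_j+\sqrt{N/(N+1)}\,z_j(x),\qquad j\le n.
$$
The system of size $N$ is obtained by adding $\eta_j(x)/\sqrt{N+1}$ to $r_j$, where the $\eta_j$ are fresh Gaussian processes with covariance $R_{12}$. The system of size $N+1$ has a new block $u$. It is obtained by adding instead $\eta_j'(u)/\sqrt{N+1}$, where $\eta'_j$ has covariance $u\cdot u'/M$, and then including $n'\le\delta M+1$ new rows.

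Define
$$
\Gamma_{12}=\frac{\sum_j\rho'(r_j(x^1))\rho'(r_j(x^2))}{M(N+1)},\qquad D(x)=\frac{\sum_j\rho''(r_j(x))}{M(N+1)}.
$$
Expand the change in the loss of the old rows. The linear terms are conditionally Gaussian. In the larger system the linear term is $-u\cdot h(x)$, where $h$ has covariance $\Gamma_{12}I$. In the smaller system it is $-h'(x)$, where $h'$ has covariance $MR_{12}\Gamma_{12}$.

In both systems the remainder is $Md\,D(x)/2+o(1)$ in probability, by the law of large numbers and the bound on $\rho'''$. It is nonnegative, and at most $K/(2(N+1))$ times the sum of squares of the fresh Gaussians. Moreover
$$
\max_x\Gamma(x,x)\le C(1+\|X\|^2+\|w\|^2/p),
$$
and the right side is bounded in $L^2$ and bounded with high probability. By Jensen's inequality the increments are bounded uniformly in $\xi$, and the event on which $\Gamma$ is large contributes $o(1)$.

*b) Choice of subsequence.* By Theorem IV.2(1), we can choose $N\to\infty$ and values of $\xi$ with two properties. The increments converge to a value no greater than the lower limit of their averages over $\xi$. The GG errors vanish, both for $\langle\cdot\rangle$ and for the measure $\langle\cdot\rangle_-$ with rows 1 and 2 deleted. We may also assume that both overlap arrays converge and that $n'$ is constant.

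Let $\zeta$ be the limiting overlap law for $\langle\cdot\rangle_-$. Choose $\omega_i\in\Omega_\beta$ with $\zeta_{\omega_i}\to\zeta$. By Lemma II.4, we may assume that their functions $s_i$ converge uniformly to some $s$, and that their values of $\mathbb E\rho''(Z_d)$ converge.

*c) Identification of $\Gamma$.* We use the symmetry between rows, as in the cavity method for the perceptron [22]. The measure $\langle\cdot\rangle$ is $\langle\cdot\rangle_-$ reweighted by $e^{-\beta\psi}$, where $\psi=\rho(r_1)+\rho(r_2)$.

Lemma IV.3(1) applies to the reweighted averages below, for two reasons. First, $-\log\langle e^{-\beta\psi}\rangle_-$ is bounded in $L^1$, so the denominators are bounded away from zero in probability. Second, $(\rho')^2\le2K\rho$, and reweighting by $e^{-\beta\psi}$ decreases the mean of every increasing function of $\psi$. Since $\mathbb EW^4<\infty$, products of four factors $\rho'$ are uniformly integrable.

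We may therefore compute on the cascades $\omega_i$. By Theorem IV.1(2), reweighting preserves the overlap law. Given $T=t$, the two rows are independent, and each satisfies
$$
\mathbb E\,\rho'(r_j(\alpha^1))\rho'(r_j(\alpha^2))=\mathbb EY_t^2=s_i(t)/\delta,
$$
because $Y$ is a martingale. Thus $\langle\cdot\rangle$ also has limiting overlap law $\zeta$, and
$$
\mathbb E\Big\langle\prod_{j=1,2}\big[\rho'(r_j(x^1))\rho'(r_j(x^2))-s(R_{12})/\delta\big]\Big\rangle\to0 .
$$
Exchangeability of the rows gives $\mathbb E\langle(\Gamma_{12}-s(R_{12}))^2\rangle\to0$. The same computation with one sample shows that $\Gamma_{11}\to s(d)$ and that $D$ converges to a constant.

*d) The increment.* By the bounds in a) and the uniform integrability argument of Lemma IV.3(2), both Taylor remainders may be replaced by their common constant limit. This constant cancels.

The covariance arrays of $h$, $h'$ and the new rows converge to those given by $s(T)I$, $MTs(T)$ and $T$. Apply Lemma IV.3(2), Theorem IV.1(1), and the additivity of the recursion over independent processes. The increment converges to
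$$
\lim_i\Big[\Psi_M(\omega_i)-\frac{n'}MJ(\omega_i)-\frac12\int_0^dm^{(i)}\,(ts_i)'\,dt\Big],
$$
where $m^{(i)}$ is the step function of $\omega_i$. Since $n'\le\delta M+1$ and $0\le J\le C$, the lemma follows. ∎

**Proposition V.4 (upper bound).** For all $\varepsilon_0,\eta>0$, with high probability some $b$ in the $\varepsilon_0$-shell satisfies $L(b)/p\le\mathcal E(d)+\eta$.

*Proof.* Construct $\Sigma$ and $c$ from the signal in dimension $M$, with a small $\varepsilon$. Since $\Psi_M\ge M^{-1}\mathcal TV_\Sigma$, Lemmas III.2 and III.3 give
$$
\liminf_{M\to\infty}\big(\Psi_M(\omega)-Q(\omega)\big)\ge-\mathcal E(d)-C\varepsilon \tag{12}
$$
for each $\omega\in\Omega_\beta$.

This bound is uniform on $\Omega_\beta$. Indeed, realize $\omega$ and $\tilde\omega$ on one cascade, allowing steps of variance zero. Gaussian interpolation and Theorem IV.1(2) give
$$
|\Psi_M(\omega)-\Psi_M(\tilde\omega)|\le\frac{\beta d}2\Big(|s(d)-\tilde s(d)|+\mathbb E|s(T)-\tilde s(\tilde T)|\Big),
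$$
where $T$ and $\tilde T$ are coupled monotonically. By Lemma II.4, the pairs $(\zeta_\omega,s)$ form a totally bounded set for the Wasserstein and uniform distances. On this set the $\Psi_M$ are uniformly equicontinuous, and $Q$ is uniformly continuous by (6) and the continuity of $J$. So it suffices to apply (12) on a finite net.

We have $\min H\le-\beta^{-1}\log\sum_xe^{-\beta H(x)}+C_\varepsilon p/\beta$. Lemma V.3 now gives
$$
\limsup_{M\to\infty}\ \limsup_{N\to\infty}\ \mathbb E\min H/p\le\mathcal E(d)+C\varepsilon+C_\varepsilon/\beta .
$$
Choose $\varepsilon$ small, then $\beta$ large, then $M$ large.

For large $p$, a permutation of $\theta$ is within $\varepsilon\sqrt p$ of the periodic repetition of the signal of dimension $M$. The fewer than $M$ leftover coordinates can be set to zero. By (8), each $x\in\Sigma^N$ then gives a vector $b$ with $\|b-\theta-x\|\le4\varepsilon\sqrt p$ and $G(b)\le c(x)+o(p)$. Remark V.1 completes the proof. ∎

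## VI. Estimation error and recovery

For $I\subset[0,\infty)$, let $L_p(I)$ be the infimum of $L(b)/p$ over the vectors whose error lies in $I$.

**Theorem VI.1 (exact asymptotics).** Assume (I, II). Then $\mathcal E$ is finite and lower semicontinuous on $[0,\infty)$. For each nonempty $I$ and $\eta>0$, with high probability,
$$
L_p(I)\ge\min_I\mathcal E-\eta\quad\text{if $I$ is compact},
$$
$$
L_p(I)\le\inf_I\mathcal E+\eta\quad\text{if $I$ is open in }[0,\infty).
$$

*Proof.* With high probability, $0\le L\le Cp$ on any fixed bounded range of errors. The two propositions therefore show that $\mathcal E$ is bounded on bounded sets. Proposition V.4 gives the statement for open sets.

By Proposition V.2, each $d>0$ has a neighborhood $I$ with $L_p(I)\ge\mathcal E(d)-\eta$. The same is true at $d=0$. Indeed, a vector of error at most $\varepsilon$ can be moved to error exactly $\varepsilon$ by changing one coordinate, and this increases $L$ by at most $C\sqrt\varepsilon\,p$. Hence $L_p([0,\varepsilon])\ge\mathcal E(\varepsilon)-C\sqrt\varepsilon-\eta/2$.

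These local bounds give the statement for compact sets. Combined with the statement for open sets, they give lower semicontinuity. ∎

To remove the restriction to bounded errors, put $g_\infty=\liminf_{|b|\to\infty}g(b)$.

**Lemma VI.2.** Suppose $\rho(z)\to\infty$ as $|z|\to\infty$. Let $L_0<\infty$, and assume $\delta>1$ or $L_0<\delta g_\infty$. Then, with high probability, all $b$ with $L(b)\le L_0p$ have error bounded by a constant.

*Proof.* There are $B<\infty$ and $\delta'<\delta$ such that every such $b$ has at most $\delta'p$ entries exceeding $B$ in magnitude. (If $\delta>1$, take $\delta'=1$.)

For a fixed unit vector $u$, a volume bound gives $\mathbb P(\|Xu\|_1\le2\kappa\sqrt p)\le(C\kappa)^n$. The $\delta'p$-sparse unit vectors have a $\kappa/C$-net of size at most $2^p(C/\kappa)^{\delta'p}$. For small $\kappa$, a union bound shows that with high probability $\|Xu\|_1\ge\kappa\sqrt p\,\|u\|$ for all $\delta'p$-sparse $u$.

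Since $\rho$ grows at least linearly, $\|y-Xb\|_1\le Cp$. Apply the preceding inequality to the vector of large entries of $b$. ∎

**Corollary VI.3 (global minimizers).** Assume (I, II), that $\rho(z)\to\infty$ as $|z|\to\infty$, and that $\delta>1$ or $\inf\mathcal E<\delta g_\infty$. Then $\mathcal E$ attains its minimum, and
$$
\inf L/p\to\min\mathcal E\quad\text{in probability}.
$$
If $L(\hat b)\le\inf L+o(p)$, then the distance from $\|\hat b-\theta\|^2/p$ to $\arg\min\mathcal E$ tends to zero in probability.

*Proof.* Apply Lemma VI.2 with $L_0$ slightly above $\inf\mathcal E$. It confines the near-minimizers to a compact range of errors. By Theorem VI.1, $\mathcal E\ge L_0$ outside that range, so the minimum is attained. Now apply Theorem VI.1 to this range, and to what remains of it after a neighborhood of $\arg\min\mathcal E$ is removed. ∎

The last hypothesis is automatic for $\ell^q$ penalties with $q>0$. For bounded penalties with $\delta<1$, it says that one can do better than interpolating the data with $n$ large coefficients.

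Continuity of the shrinkage mapping was a design goal in [1]. It turns out to be necessary for the replica symmetric formula.

**Corollary VI.4 (discontinuous shrinkage).** Let $\rho(z)=z^2/2$ and $d>0$. Suppose that (5) attains its supremum at a point with $\nu,\lambda>0$, and that $S_\lambda$ has a jump. Then $\mathcal E(d)$ is strictly larger than Gordon's bound.

In particular, this holds for positive multiples of the $\ell^q$ penalties, $0\le q<1$, whenever $\delta(\sigma^2+d)>d$. For $\delta>1$, this covers every $d>0$.

*Proof.* Write $\varphi=\varphi_{\lambda,\Theta}$. Since $\varphi$ is convex and not affine, $\partial_\nu P_0<0$ at $\nu=1$. The maximum is therefore stationary in both $a=1/\nu$ and $\lambda$. Stationarity in $\lambda$ says that $\mathbb E\varphi'(z)^2=d$, where $z\sim N(0,\delta\tau^2/a^2)$.

Take $k=1$, $t_0=d-\Delta$ and $m_1=\mu$, and put $v=\delta\Delta/a^2$. To first order in $\mu$, both $\int A^{-1}$ and $s(d)$ equal their values for $k=0$ with $a$ replaced by $a+\mu(\Delta-\Delta^2/(2\tau^2))$. By (4) and stationarity in $a$,
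$$
Q-\Lambda=P_0+\frac\mu2\Big[v(d-\Delta/2)-\mathbb E\operatorname{Var}\big(\varphi(z)\mid z_0,\Theta\big)\Big]+o(\mu), \tag{13}
$$
where $z=z_0+\sqrt v\,\mathsf Z$. The expansion is justified by dominated convergence, since $|\varphi'(z)|\le C_\lambda(1+|z|+|\Theta|)$.

Conditionally on $(z_0,\Theta)$, expansion in Hermite polynomials gives
$$
\operatorname{Var}\varphi\le v\big(\mathbb E\varphi'^2-\tfrac12\operatorname{Var}\varphi'\big).
$$
Hence the bracket in (13) is at least $\frac v2\big[\mathbb E\operatorname{Var}(\varphi'(z)\mid z_0,\Theta)-\Delta\big]$. With probability at least a constant times $\sqrt v$, the point $z_0$ lies within $\sqrt v$ of the jump of the monotone function $\varphi'$. On this event the conditional variance is bounded below. The bracket is thus positive for small $\Delta$, and a small $\mu$ improves on $P_0$.

For $\ell^q$ with $0\le q<1$, every $S_\lambda$ has a jump. The function $P_0$ is upper semicontinuous on $[0,1]\times[0,\infty)$ and tends to $-\infty$ as $\lambda\to\infty$. It equals $-\infty$ if $\lambda<0$ or $\lambda=0<\nu$. It remains to exclude a maximum at $\nu=0$. Use $\varphi_{\lambda+\kappa,\theta}(z)\le\varphi_{\lambda,\theta}(0)+z^2/(2\kappa)$ with $\kappa=\nu\sqrt{\delta\tau^2/d}$. This gives
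$$
P_0(\nu,\lambda+\kappa)\ge P_0(0,\lambda)+\nu\big(\delta\tau^2-\sqrt{\delta\tau^2d}\,\big)-\delta\tau^2\nu^2/2,
$$
which exceeds $P_0(0,\lambda)$ for small $\nu>0$. ∎

Finally we consider the noiseless problem of minimizing $G(b)$ subject to $Xb=X\theta$. Take $W=0$ and $\rho(z)=z^2/2$, and let $\mathcal E_{\kappa g}$ denote (2) for the penalty $\kappa g$. Rescaling in (4) shows that, as $\kappa\downarrow0$, the function $\kappa^{-1}\mathcal E_{\kappa g}(d)$ increases to
$$
\mathcal E_=(d)=\sup_{a>0,\,m,\,\lambda}\Big\{\delta\int_0^dA^{-1}+\frac12\int_0^dm\,t\,s'\,dt-\frac{\lambda d}2-\mathbb E\,\mathcal T\varphi_{\lambda,\Theta}\Big\}.
$$

**Corollary VI.5 (noiseless recovery).** Let $\delta<1$, let $g\ge0$ be uniformly continuous, and assume $\mathbb Eg(\Theta)<\delta g_\infty$.

1. If $\mathcal E_=(d)>\mathbb Eg(\Theta)$ for all $d>0$, then the largest error of a feasible $b$ with $G(b)\le G(\theta)$ tends to zero in probability.
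2. If $\mathcal E_=(d)<\mathbb Eg(\Theta)$ for some $d>0$, then with high probability the error of every minimizer is bounded below by a positive constant.

*Proof.* Note that $G(\theta)/p\to\mathbb Eg(\Theta)$.

In the first case, Lemma VI.2 bounds the errors by some $d_1$. Given $\varepsilon>0$, the open sets $\{\kappa^{-1}\mathcal E_{\kappa g}>\mathbb Eg(\Theta)\}$ increase as $\kappa\downarrow0$ and cover $[\varepsilon,d_1]$. One of them therefore contains this interval. Theorem VI.1 for that $\kappa$ excludes all errors in it.

In the second case, Theorem VI.1 provides, for each $\kappa$, a vector with $G(b)/p\le\mathcal E_=(d)+o(1)$ and $\|X(b-\theta)\|^2\le C\kappa p$. Since $\delta<1$, the pseudoinverse of $X$ is bounded with high probability. Thus $b$ is within $C\sqrt{\kappa p}$ of a feasible vector.

Uniform continuity gives $|g(b)-g(b')|\le\varepsilon+C_\varepsilon|b-b'|$ for every $\varepsilon>0$. For small $\kappa$, the penalty of this feasible vector is therefore below $G(\theta)$ by a constant multiple of $p$. By the same inequality, no vector of sufficiently small error has so small a penalty. ∎

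## VII. Conclusion

We have determined the limiting value of Gaussian regression with a smooth convex loss and a general separable penalty, at each level of the error. No convexity of the penalty, continuity of its shrinkage, or stability condition is needed. The formula locates the errors of all global minimizers, and it differs from Gordon's bound for the $\ell^0$ and $\ell^q$ penalties in the range given by Corollary VI.4.

Several questions remain. The error has a proved limit only when $\mathcal E$ has a unique minimizer, and Corollary VI.5 leaves the case of equality undecided. Convexity of the loss is essential to Lemma III.1, so objectives in which both terms are nonconvex need another argument. Our results also concern global minimizers, and do not say when an efficient algorithm can find them.

## References

[1] J. Woodworth and R. Chartrand, "Compressed sensing recovery via nonconvex shrinkage penalties," arXiv:1504.02923.

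[2] M. Bayati and A. Montanari, "The LASSO risk for Gaussian matrices," *IEEE Trans. Inf. Theory*, vol. 58, 2012.

[3] Y. Gordon, "Some inequalities for Gaussian processes and applications," *Israel J. Math.*, vol. 50, 1985.

[4] M. Stojnic, "A framework to characterize performance of LASSO algorithms," arXiv preprint, 2013.

[5] C. Thrampoulidis, E. Abbasi, and B. Hassibi, "Precise error analysis of regularized M-estimators in high dimensions," *IEEE Trans. Inf. Theory*, vol. 64, 2018.

[6] Y. Kabashima, T. Wadayama, and T. Tanaka, "A typical reconstruction limit for compressed sensing based on $L_p$-norm minimization," *J. Stat. Mech.*, 2009.

[7] S. Rangan, A. K. Fletcher, and V. K. Goyal, "Asymptotic analysis of MAP estimation via the replica method and applications to compressed sensing," *IEEE Trans. Inf. Theory*, vol. 58, 2012.

[8] A. Bereyhi, R. R. Müller, and H. Schulz-Baldes, "Statistical mechanics of MAP estimation: General replica ansatz," *IEEE Trans. Inf. Theory*, vol. 65, 2019.

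[9] M. Stojnic, "Fully lifted random duality theory," arXiv preprint, 2023.

[10] M. Vilucchio, Y. Dandi, M. Pirio Rossignol, C. Gerbelot, and F. Krzakala, "Asymptotics of non-convex generalized linear models in high-dimensions: A proof of the replica formula," arXiv:2502.20003.

[11] A. Montanari and B. Saeed, "Topological trivialization in non-convex empirical risk minimization," arXiv:2602.14969.

[12] S. X. Liu, T. Adhikari, and P. Pandit, "Precise asymptotics of non-convex M-estimators," arXiv:2611.30798.

[13] A. Maleki, S. Sen, et al., "High-dimensional statistics: Reflections on progress and open problems," arXiv:2605.05076.

[14] F. Guerra, "Broken replica symmetry bounds in the mean field spin glass model," *Comm. Math. Phys.*, vol. 233, 2003.

[15] M. Aizenman, R. Sims, and S. L. Starr, "Extended variational principle for the Sherrington–Kirkpatrick spin-glass model," *Phys. Rev. B*, vol. 68, 2003.

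[16] D. Panchenko, *The Sherrington–Kirkpatrick Model*. Springer, 2013.

[17] J.-C. Mourrat, "Nonconvex interactions in mean-field spin glass models," *Probab. Math. Phys.*, vol. 2, 2021.

[18] H.-B. Chen and J.-C. Mourrat, "On the free energy of vector spin glasses with nonconvex interactions," *Probab. Math. Phys.*, vol. 6, 2025.

[19] A. Auffinger and W.-K. Chen, "The Parisi formula has a unique minimizer," *Comm. Math. Phys.*, vol. 335, 2015.

[20] D. Panchenko, "Free energy in the generalized Sherrington–Kirkpatrick mean field model," *Rev. Math. Phys.*, vol. 17, 2005.

[21] S. Franz and M. Leone, "Replica bounds for optimization problems and diluted spin systems," *J. Stat. Phys.*, vol. 111, 2003.

[22] M. Talagrand, *Mean Field Models for Spin Glasses*, vol. I. Springer, 2011.

[23] R. Chartrand, "Shrinkage mappings and their induced penalty functions," in *Proc. IEEE ICASSP*, 2014.
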